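\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\h}{\widehat}
\newcommand{\e}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}
\title{\bf A polylogarithmic density dependence for arithmetic progressions in sumsets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if $X,Y\subseteq\{1,\dots,N\}$ have densities $\alpha$ and $\beta$, and $L=\log(e/\alpha\beta)$, then $X+Y$ contains an arithmetic progression of length at least
$$\exp\big(cL^{-4}(\log N)^{1/2}-L^3\big),$$
where $c>0$ is absolute. This keeps Green's exponent $1/2$, while the dependence on both densities becomes polylogarithmic.
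\end{abstract}

\section{Introduction}

Let $X,Y\subseteq\{1,\dots,N\}$ be non-empty sets with $|X|=\alpha N$ and $|Y|=\beta N$. Bourgain \cite{bourgain} discovered that $X+Y$ must contain much longer arithmetic progressions than its density alone guarantees. He found one of length
$$\exp\big(c(\alpha\beta\log N)^{1/3}-\log\log N\big).$$
Green \cite{green} raised the exponent $1/3$ to $1/2$, and Sanders \cite{sanders} gave another proof of that result. A construction of Ruzsa \cite{ruzsa} shows that the exponent cannot exceed $2/3$, even for sets of constant density.

Later work concerned the dependence on the densities. Croot and Sisask \cite{cs} made it logarithmic for one of the two sets, at the price of a smaller exponent. Croot, {\L}aba and Sisask \cite{cls} recovered the exponent $1/2$ and obtained a progression of length
\begin{equation}\label{cls}
\exp\Big(c\Big(\frac{\alpha\log N}{\log^3(2/\beta)}\Big)^{1/2}-\log(\beta^{-1}\log N)\Big).
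\end{equation}
All these bounds depend polynomially on the larger density, and they say nothing once both densities are below $1/\log N$. For such sets one has the theorem of Croot, Ruzsa and Schoen \cite{crs}, which gives a progression of length only $\Omega(\log N/\log(2/\alpha\beta))$. Our main result removes the polynomial dependence on the density altogether.

\begin{theorem}\label{main}
There are absolute constants $C,c>0$ with the following property. Let $X,Y\subseteq\{1,\dots,N\}$ be non-empty, with $|X|=\alpha N$ and $|Y|=\beta N$, and put $L=\log(e/\alpha\beta)$. If $k\ge2$ and
\begin{equation}\label{condition}
\log N\ge CL^8(\log k+L)(\log k+L^3),
\end{equation}
then $X+Y$ contains an arithmetic progression of length $k$. In particular, it contains one of length at least
$$\exp\big(cL^{-4}(\log N)^{1/2}-L^3\big).$$
\end{theorem}

Thus the length $\exp((\log N)^{1/2-o(1)})$ is reached whenever $\alpha\beta\ge\exp(-(\log N)^{o(1)})$. To deduce this from \eqref{cls} one needs a set of density $(\log N)^{-o(1)}$. Moreover, \eqref{condition} gives a progression of length $\exp(c(\log N)^{1/12})$ as long as $\alpha\beta\ge\exp(-c(\log N)^{1/12})$. The theorem does not narrow the gap between the exponents $1/2$ and $2/3$, and it does not apply to sets of size $N^{1-\e}$.

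As an application we consider a mixed form of the theorems of Schur and van der Waerden. Let $S(k)$ be the least $N$ such that every red and blue colouring of $\{1,\dots,N\}$ has a red solution of $x+y=z$ or a blue arithmetic progression of length $k$. This function grows quasi-polynomially.

\begin{theorem}\label{schur}
There are absolute constants $C,c>0$ such that for all $k\ge2$
$$\exp(c\log^2k)\le S(k)\le\exp(C\log^{12}k).$$
\end{theorem}

We use the method of Kelley and Meka \cite{km}, in the Bohr set form developed by Bloom and Sisask \cite{bs}. Hunter and Pohoata \cite{hp} applied this method to subspaces in sumsets over $\mathbb F_2$. It yields a Bohr set of which $X+Y$ misses a proportion at most $e^{-\ell}$. However, it intersects about $\ell$ translates of a set, and the resulting bound on the rank is a power of $\ell$ higher than the first. The exponent $1/2$ requires a rank linear in $\ell$.

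To achieve this we treat the very sparse set of popular differences as a summand, and sift its convolution with the dense set. Then only $O(L)$ translates are needed, and just one of the two sifted sets has a density depending on $\ell$. The almost-periodicity theorem of Schoen and Sisask \cite{ss} is linear in the logarithm of that density. Sifting with unequal parameters also appears, for graphs, in the work of Kelley, Lovett and Meka \cite{klm}.

\section{Notation}

All implied constants are absolute. Let $p$ be a prime and let $G=\Z/p\Z$. For $f,g:G\to\R$ we put
$$\h f(t)=\sum_x f(x)e^{-2\pi itx/p},\qquad f*g(x)=\sum_yf(y)g(x-y),\qquad f\circ g(x)=\sum_yf(x+y)g(y),$$
so that $\h{f*g}=\h f\,\h g$ and $\h{f\circ f}=|\h f|^2$. For a non-empty set $V$ we write $\mu_V=1_V/|V|$. If $\nu$ is a symmetric probability measure on $G$ and $m$ is a positive integer, then Fourier inversion gives
\begin{equation}\label{moments}
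\sum_x\nu(x)f(x)^m=p^{-m}\sum_{t_1,\dots,t_m}\h f(t_1)\cdots\h f(t_m)\,\h\nu(t_1+\dots+t_m).
\end{equation}
We also write $\|f\|_{m,\nu}=(\sum_x\nu(x)|f(x)|^m)^{1/m}$.

For a non-empty set $\Gamma$ of characters of $G$ and $\rho>0$, the set
$$B=B(\Gamma,\rho)=\{x\in G:\ |\gamma(x)-1|\le\rho\ \text{ for all }\gamma\in\Gamma\}$$
is a Bohr set of rank $r=|\Gamma|$ and radius $\rho$. Its dilates $B_\lambda=B(\Gamma,\lambda\rho)$ are symmetric and satisfy $B_\lambda+B_{\lambda'}\subseteq B_{\lambda+\lambda'}$. We say that $B$ is regular if
$$1-12r|\lambda|\le |B_{1+\lambda}|/|B|\le1+12r|\lambda|\qquad\text{whenever }|\lambda|\le1/(12r).$$
This notion and the next lemma are due to Bourgain. We use the normalisation of \cite{ss}.

\begin{lemma}{\rm\cite{bourgain-triples,ss}}\label{regular}
For every Bohr set $B$ there is $\lambda\in[1/2,1]$ such that $B_\lambda$ is regular.
\end{lemma}

A set that almost fills a regular Bohr set contains a long progression. A statement of this kind was used by Sanders \cite{sanders}.

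\begin{lemma}\label{progression}
Let $B$ be a regular Bohr set of rank $r$ and radius $\rho\le1$, and let $p>(200rk/\rho)^r$. If $|B\setminus V|<|B|/(2k)$, then $V$ contains a $k$-term progression with non-zero difference.
\end{lemma}

\pf Divide the unit circle into at most $200rk/\rho$ arcs of length at most $\rho/(24rk)$. By the pigeonhole principle there is a non-zero $t\in B_{1/(24rk)}$. The set $B_{1-1/(24r)}$ has at least $|B|/2$ elements $x$, and for each of them $x,x+t,\dots,x+(k-1)t\in B$. At most $k|B\setminus V|<|B|/2$ of these progressions meet $B\setminus V$.\qed

\section{Proof of Theorem \ref{main}}

The one deep result that we quote is the following case of \cite[Theorem 5.4]{ss}. It rests on the almost-periodicity method of Croot and Sisask \cite{cs}.

\begin{lemma}{\rm\cite{ss}}\label{periodicity}
Let $0<\e<1$, let $B$ be a regular Bohr set of rank $r$ and radius $\rho$, and let $U,W,T\subseteq G$ be non-empty. Suppose that $|U+B|\le J|U|$ and $\eta:=|W|/|T|\le1$. Then there is a regular Bohr set $B^*\subseteq B$ of rank at most $r+r'$ and radius $\Omega(\rho\e\eta^{1/2}/(r^2r'))$, where
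$$r'\ll\e^{-2}\log^2(2/\e\eta)\log(2/\eta)\log(2J),$$
such that for all $x\in G$ and $t\in B^*$
$$|\mu_U*\mu_W*1_T(x+t)-\mu_U*\mu_W*1_T(x)|\le\e.$$
\end{lemma}

The next two lemmas share the following setting. We are given $0<\delta\le1$ and we put $L=\log(e/\delta)$. The set $B$ is a regular Bohr set of rank $r$ and radius $\rho$, and $B'=B_\tau$ is a regular dilate with
\begin{equation}\label{tau}
\frac{\delta}{4800r}\le\tau\le\frac{\delta}{2400r},
\end{equation}
which exists by Lemma \ref{regular}. Then
\begin{equation}\label{boundary}
|B_{1-2\tau}|\ge(1-\delta/100)|B|\qquad\text{and}\qquad |B_{1+2\tau}|\le1.01|B|.
\end{equation}
For $Z\subseteq B$ with $|Z|=\zeta|B|>0$ we define
$$R_Z(x)=\frac{|Z\cap(Z+x)|}{\zeta^2|B|}.$$

We first show that either $X+Y$ almost covers a translate of $B'$, or one of the summands has unusually popular differences. The argument is the H\"older and positivity step of \cite{km,bs}, with the conclusion expressed through a level set.

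\begin{lemma}\label{popular}
Let $X,Y\subseteq B$ have at least $\delta|B|$ elements each, and let $\ell$ be a positive integer. Then at least one of the following holds.
\begin{itemize}
\item[(i)] There is $v\in G$ such that $|(v+B')\setminus(X+Y)|\le e^{-\ell}|B'|$.
\item[(ii)] There are $Z\in\{X,Y\}$, a number $K\ge6/5$ and a subset $E$ of a translate of $B'$ such that $|E|\ge K^{-130\ell}|B'|$ and $R_Z\ge K$ on $E$.
\end{itemize}
\end{lemma}

\pf Put $\nu=\mu_{B'}*\mu_{B'}$. This measure is symmetric, is supported on $B_{2\tau}$, and has $\h\nu\ge0$. It is also an average of uniform measures on translates of $B'$. Hence, if (i) fails, then
\begin{equation}\label{missed}
\nu\big(G\setminus(X+Y)\big)>e^{-\ell}.
\end{equation}
For $Z\in\{X,Y\}$ let $f_Z=|B|\mu_Z-1_B$, and put
$$F=\frac{f_X*f_Y}{|B|},\qquad F_Z=\frac{f_Z\circ f_Z}{|B|}.$$
If $x\in B_{2\tau}$, then $B_{1-2\tau}\subseteq x+B$. By \eqref{boundary}, every $V\subseteq B$ with $|V|\ge\delta|B|$ therefore satisfies $0.99\le|V\cap(x+B)|/|V|\le1$. Expanding the convolutions, we find that on $B_{2\tau}$ the functions
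\begin{equation}\label{errors}
F-|B|\,\mu_X*\mu_Y\quad\text{and}\quad F_Z-R_Z\quad\text{take values in }[-1.01,-0.98].
\end{equation}
Together with \eqref{missed} this gives $\|F\|_{4\ell,\nu}\ge0.98e^{-1/4}>3/4$.

We have $\h{F_X},\h{F_Y}\ge0$ and $|\h F|^2=\h{F_X}\h{F_Y}$. Since $\h\nu\ge0$, formula \eqref{moments} and the Cauchy--Schwarz inequality show that
$$\|F\|_{4\ell,\nu}^2\le\|F_X\|_{4\ell,\nu}\|F_Y\|_{4\ell,\nu}.$$
Put $m=4\ell+1$. For some $Z\in\{X,Y\}$ we then have $\|F_Z\|_{m,\nu}\ge\|F_Z\|_{4\ell,\nu}\ge3/4$. By \eqref{moments} again, $\sum_x\nu(x)F_Z(x)^m\ge0$. As $m$ is odd, it follows that
\begin{equation}\label{positive}
\sum_x\nu(x)\max(F_Z(x),0)^m\ge\frac12\Big(\frac34\Big)^m.
\end{equation}
There is some $u\ge1/4$ with $\nu(\{F_Z\ge u\})\ge(8u)^{-2m}$. Indeed, otherwise the left side of \eqref{positive} would be at most
$$4^{-m}+\int_{1/4}^\infty mu^{m-1}(8u)^{-2m}\,du=4^{-m}+16^{-m}<\frac12\Big(\frac34\Big)^m.$$
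Let $K=u+0.98$. Then $K\ge6/5$ and $8u\le8K\le K^{13}$, so by \eqref{errors}
$$\nu(\{R_Z\ge K\})\ge K^{-26m}\ge K^{-130\ell}.$$
The set $\{R_Z\ge K\}$ has at least this density on some translate of $B'$, and (ii) follows.\qed

The next lemma is the main step. What matters is that the rank depends linearly on $\log(1/\sigma)$.

\begin{lemma}\label{increment}
Let $Z\subseteq B$ with $|Z|=\zeta|B|$ and $\zeta\ge\delta$, and let $K\ge6/5$. Suppose that $R_Z\ge K$ on a subset $E$ of a translate of $B'$, where $|E|=\sigma|B'|>0$. Then there is a regular Bohr set $B^*\subseteq B'$ of rank at most $r+r'$ and radius at least $\rho e^{-O(L^2)}(r+r')^{-6}$, where
$$r'\ll L^7\big(L+\log(1/\sigma)\big),$$
such that $|Z\cap(x+B^*)|\ge K^{1/2}\zeta|B^*|$ for some $x\in G$.
\end{lemma}

\pf Put $h=\zeta^{-1}\mu_E*1_Z$. The mean of $h$ on $Z$ equals the mean of $R_Z$ on $E$, because both are equal to
$$\frac{|\{(x,y)\in Z\times E:\ x-y\in Z\}|}{\zeta|Z||E|}.$$
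Let $q=\lceil100\log(400/\delta)\rceil$, so that $q\ll L$. By Jensen's inequality,
\begin{equation}\label{hq}
\sum_{x\in B}h(x)^q\ge\sum_{x\in Z}h(x)^q\ge\zeta K^q|B|.
\end{equation}

By Lemma \ref{regular} we may choose regular Bohr sets $B''=B'_\kappa$ and $B'''=B''_{\kappa'}$ with $\kappa,\kappa'\in[1/(24r),1/(12r)]$. Then
$$|B'+B''|\le2|B'|\qquad\text{and}\qquad|B''+B'''|\le2|B''|.$$
Let $D=E-B''$, and note that $|D|\le2|B'|=2|E|/\sigma$. For $s=(s_1,\dots,s_q)\in D^q$ define
$$U_s=B''\cap\bigcap_{i=1}^q(E-s_i),\qquad W_s=B_{1+\tau}\cap\bigcap_{i=1}^q(Z+s_i).$$
Fix $u\in B''$ and $w\in B_{1+\tau}$. The substitution $y_i=s_i+u\in E$ shows that
\begin{equation}\label{count}
|\{s:u\in U_s\}|=|E|^q,\qquad|\{s:u\in U_s,\ w\in W_s\}|=\big(\zeta|E|\,h(u+w)\big)^q.
\end{equation}
Write $M=\zeta^{q+1}|E|^q|B''||B|$. Since $B\subseteq u+B_{1+\tau}$ for each $u\in B''$, we get from \eqref{hq} and \eqref{count} that
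\begin{equation}\label{total}
\sum_s|U_s||W_s|\ge K^qM.
\end{equation}
Next let
$$T=\{x\in B_{1+2\tau}:\ h(x)\ge0.99K\}.$$
Call a pair $(u,w)$ bad if $u+w\notin T$, and let $b(s)$ be the number of bad pairs in $U_s\times W_s$. All the sums $u+w$ lie in $B_{1+2\tau}$. Thus \eqref{boundary}, \eqref{count} and the choice of $q$ give
\begin{equation}\label{bad}
\sum_sb(s)\le2\zeta^{-1}(0.99)^qK^qM\le\frac{K^qM}{200}.
\end{equation}

We need separate lower bounds for the two sets, and the one for $W_s$ must not involve $\sigma$. Say that $s$ is admissible if
\begin{equation}\label{sizes}
|W_s|\ge\tfrac18\zeta^{q+1}|B|\qquad\text{and}\qquad|U_s|\ge\tfrac1{16}(\sigma/2)^q\zeta^{q+1}|B''|.
\end{equation}
By \eqref{count} we have $\sum_s|U_s|=|E|^q|B''|$. So the tuples violating the first inequality contribute at most $M/8$ to the sum in \eqref{total}. There are at most $(2|E|/\sigma)^q$ tuples in all, and $|W_s|\le2|B|$. So those violating the second inequality also contribute at most $M/8$. Hence the admissible tuples contribute at least $\frac34K^qM$. Comparing with \eqref{bad}, we find an admissible $s$ with $b(s)\le|U_s||W_s|/100$.

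Put $U=U_s$, and let $W$ consist of the $\lceil|W_s|/2\rceil$ elements of $W_s$ that occur in the fewest bad pairs. At most one hundredth of the pairs in $U\times W$ are bad, that is,
\begin{equation}\label{almost}
\mu_U*\mu_W*1_{-T}(0)\ge0.99.
\end{equation}
Some $u\in U$ occurs in at most $|W_s|/100$ bad pairs, so $|T|\ge0.99|W_s|$ and therefore $|T|\ge|W|$. By \eqref{boundary} and \eqref{sizes}, the quantities $\eta=|W|/|T|$ and $J=|U+B'''|/|U|$ satisfy
$$\delta^{q+1}/32\le\eta\le1,\qquad J\le32(2/\sigma)^q\delta^{-q-1}.$$
In particular
$$\log(2/\eta)\ll L^2\qquad\text{and}\qquad\log(2J)\ll L\big(L+\log(1/\sigma)\big).$$

We apply Lemma \ref{periodicity} with $\e=1/100$ to the sets $U,W,-T$ and the Bohr set $B'''$, whose radius is $\Omega(\rho\delta r^{-3})$. This produces a regular Bohr set $B^*\subseteq B'''$ with the stated rank and radius. By \eqref{almost}, for each $t\in B^*$ we have $u+w-t\in T$ for a proportion at least $0.98$ of the pairs $(u,w)\in U\times W$. As $h\ge0$, the mean of $h(u+w-t)$ over $U\times W\times B^*$ is at least $0.98\cdot0.99K>0.97K$. By the definition of $h$ there are $u\in U$, $w\in W$ and $y\in E$ such that $x=u+w-y$ satisfies
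$$|Z\cap(x+B^*)|\ge0.97K\zeta|B^*|\ge K^{1/2}\zeta|B^*|.$$
The last inequality holds because $K\ge6/5$.\qed

We now iterate these two lemmas.

\begin{lemma}\label{cover}
Let $X,Y\subseteq G$ be non-empty, let $\delta=|X||Y|/p^2$ and $L=\log(e/\delta)$, and let $\ell$ be a positive integer. Then there is a regular Bohr set $B'$ of rank $O(L^8(L+\ell))$ and radius between $\exp(-O(L^3+\ell))$ and $1$ such that, for some $v\in G$,
$$|(v+B')\setminus(X+Y)|\le e^{-\ell}|B'|.$$
\end{lemma}

\pf We construct regular Bohr sets $B^i$ and sets $X_i,Y_i\subseteq B^i$ of relative densities $\alpha_i,\beta_i$. The set $X_i$ will lie in a translate of $X$, the set $Y_i$ in a translate of $Y$, and we will have $\alpha_i\beta_i\ge\delta$. In particular $\alpha_i,\beta_i\ge\delta$. We start from $X_0=X$, $Y_0=Y$ and $B^0=G$, viewed as the Bohr set of radius $1$ given by the trivial character.

At stage $i$ we apply Lemma \ref{popular} to $X_i,Y_i\subseteq B^i$, and we stop if (i) holds. Otherwise (ii) holds with some $K_i\ge6/5$, and by symmetry we may assume that $Z=X_i$. Lemma \ref{increment} gives a regular Bohr set $B^{i+1}\subseteq B^i_\tau$ such that $X_i$ has density at least $K_i^{1/2}\alpha_i$ on one of its translates. The rank grows by at most
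$$r'_i\ll L^7(L+\ell\log K_i).$$
Furthermore,
$$\sum_{y\in B^i_{1+\tau}}|Y_i\cap(y+B^{i+1})|=|Y_i||B^{i+1}|,$$
so by \eqref{boundary} the set $Y_i$ has density at least $\beta_i/1.01$ on some translate of $B^{i+1}$. Shifting these two pieces separately, we obtain $X_{i+1},Y_{i+1}\subseteq B^{i+1}$ with
$$\alpha_{i+1}\beta_{i+1}\ge\frac{K_i^{1/2}}{1.01}\,\alpha_i\beta_i\ge K_i^{1/4}\alpha_i\beta_i.$$

The product of the densities never exceeds $1$, so $\sum_i\log K_i\le4L$. Hence the process stops after $O(L)$ stages, and all the ranks are at most
$$r_*=1+\sum_ir'_i\ll L^8(L+\ell).$$
At each stage the radius is multiplied by at least $e^{-O(L^2)}r_*^{-6}$. By \eqref{tau}, the dilate $B'$ used at the last stage therefore has radius at least
$$\exp\big(-O(L^3+L\log r_*)\big)\ge\exp\big(-O(L^3+\ell)\big).$$
Here we used $L\log(2\ell)\le L^2+\log^2(2\ell)\ll L^2+\ell$. The radius of $B'$ is at most $1$, since we may assume that no radius exceeds $4$: a Bohr set of radius at least $4$ equals $G$ and is regular. Finally, $X_i+Y_i$ lies in a translate of $X+Y$, so (i) gives the assertion.\qed

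\noindent{\bf Proof of Theorem \ref{main}.} Choose a prime $p$ with $4N<p\le8N$ and regard $X$ and $Y$ as subsets of $G$. Then $|X||Y|/p^2\ge\alpha\beta/64$, so the parameter $L$ changes by a bounded factor. Apply Lemma \ref{cover} with $\ell=\lceil\log(4k)\rceil$, and let $r$ and $\rho$ be the rank and the radius of the resulting Bohr set $B'$. We have
$$r\log(200rk/\rho)\ll L^8(L+\log k)(L^3+\log k).$$
If $C$ is large enough, then \eqref{condition} implies that $p>(200rk/\rho)^r$. Lemma \ref{progression}, applied with $V=X+Y-v$, gives $x_1,\dots,x_k\in X+Y\subseteq\{2,\dots,2N\}$ that form a non-constant progression modulo $p$. The integers $x_{j-1}-2x_j+x_{j+1}$ are divisible by $p$ and smaller than $p$ in absolute value. They vanish, so the $x_j$ form a progression in $\Z$.

For the second assertion put $\lambda=cL^{-4}(\log N)^{1/2}$. If $\lambda\le L^3$, there is nothing to prove. Otherwise $k=\lceil e^{\lambda-L^3}\rceil$ satisfies $\log k+L^3\le\lambda+1\le2\lambda$, so \eqref{condition} holds provided that $4c^2C\le1$.\qed

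\section{Proof of Theorem \ref{schur}}

For the upper bound we follow Green \cite{green} in passing from sumsets to colourings. Suppose that $N\ge8k$ and that a colouring of $\{1,\dots,N\}$ has no blue progression of length $k$. Every block of $k$ consecutive integers contains a red one. So the set $X$ of red integers not exceeding $N/2$ has at least $N/(4k)$ elements. We apply Theorem \ref{main} with $Y=X$, in which case $L\ll\log k$. If $\log N\ge C\log^{12}k$ with $C$ large, then $X+X\subseteq\{1,\dots,N\}$ contains a progression of length $k$. One of its terms is red, and this is a red solution of $x+y=z$.

For the lower bound we pull back a subset of a torus by a random homomorphism, as Green \cite{green-vdw} and Hunter \cite{hunter} did for van der Waerden numbers. We may assume that $k$ is large. Put $d=\lfloor\log k/(4\log21)\rfloor$, so that $21^d\le k^{1/4}$, and let $N$ be the largest integer below $k^{d/50}$. Given $\theta\in(\R/\Z)^d$, colour $n\le N$ red if
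\begin{equation}\label{red}
\sum_{i=1}^d\cos(2\pi n\theta_i)<-d/2,
\end{equation}
and blue otherwise. There is no red solution of $x+y=z$, because for all real $a,b$
$$3+2\big(\cos a+\cos b+\cos(a+b)\big)=|1+e^{ia}+e^{-ib}|^2\ge0.$$
It remains to choose $\theta$ so that every $k$-term progression has a red term.

Let $\|\cdot\|$ denote the distance to the nearest integer. Say that $I\subseteq\{1,\dots,d\}$ is free for $\omega\in(\R/\Z)^d$ if $\|\xi\cdot\omega\|>k^{-1/2}$ for every non-zero $\xi\in\{-10,\dots,10\}^d$ supported on $I$. If $I$ is a maximal free set, then for each $j\notin I$ there is $\xi\in\{-10,\dots,10\}^d$, supported on $I\cup\{j\}$, with $\xi_j\ne0$ and $\|\xi\cdot\omega\|\le k^{-1/2}$.

Now fix $I$, choose $\omega$ uniformly at random, and condition on $(\omega_i)_{i\in I}$. The events just described are independent for different $j$, and each has probability at most $2\cdot21^dk^{-1/2}\le2k^{-1/4}$. Hence the probability that $\omega$ has no free set of size at least $0.9d$ is at most
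$$2^d(2k^{-1/4})^{d/10}\le k^{-d/50}.$$
If $\theta$ is uniform, then so is $t\theta$ for each positive integer $t$. We can therefore fix $\theta$ such that $t\theta$ has a free set of size at least $0.9d$ for every $1\le t\le N$.

Consider a progression $P\subseteq\{1,\dots,N\}$ of length $k$ and difference $t$, and let $I$ be such a free set for $t\theta$. Let $\phi(x)$ be the multiple of $(1-\cos2\pi x)^9$ with $\int_0^1\phi=1$. Then
$$\int_0^1\phi(x)\cos(2\pi x)\,dx=-\binom{18}{10}\Big/\binom{18}{9}=-0.9.$$
The trigonometric polynomial
$$H(x)=\prod_{i\in I}\phi(x_i)\cdot\sum_{i\in I}\big(-\cos(2\pi x_i)-0.8\big)$$
thus has constant term $|I|/10\ge0.09d$. Its frequencies lie in $\{-10,\dots,10\}^d$ and are supported on $I$, and its coefficients are at most $\int|H|\le2d$ in absolute value. For each non-zero frequency $\xi$, summing a geometric series gives
$$\Big|\frac1k\sum_{n\in P}e^{2\pi in\xi\cdot\theta}\Big|\le\frac1{2k\|\xi\cdot t\theta\|}\le\frac1{2\sqrt k}.$$
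It follows that
$$\frac1k\sum_{n\in P}H(n\theta)\ge0.09d-21^d\,d\,k^{-1/2}>0.$$
So $H(n\theta)>0$ for some $n\in P$. Since $\phi\ge0$, this $n$ satisfies
$$\sum_{i=1}^d\cos(2\pi n\theta_i)<-0.8|I|+(d-|I|)\le-0.62d,$$
and by \eqref{red} it is red. We conclude that $S(k)\ge N+1\ge k^{d/50}\ge\exp(c\log^2k)$.\qed

\end{document}
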